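\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dF}{d_F}
\newcommand{\DS}{\mathcal{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Constant-factor approximation of the Fr\'echet distance\\ in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm to compare two curves up to reparametrisation. For every $\varepsilon>0$, it approximates the Fr\'echet distance between polygonal curves with $n$ edges within a constant factor, in expected time $O(n^{1+\varepsilon})$. The same holds for the discrete Fr\'echet distance in any metric space. Each piece of a curve is described by an object which is invariant under reparametrisation and additive under concatenation, so that a recurring piece has to be described only once. As an application, we test whether a signal is a noisy reparametrisation of a given periodic function.
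\end{abstract}

\section{Introduction}
We study the time needed to compare two curves whose parametrisations are unrelated. Let $P$ and $Q$ be polygonal curves in $\R^d$, with $d$ fixed and at most $n$ edges each. Their \emph{Fr\'echet distance} is
\begin{equation}\label{eq:frechet}
\dF(P,Q)=\min_{\gamma_1,\gamma_2}\ \max_{t\in[0,1]}\Vert P(\gamma_1(t))-Q(\gamma_2(t))\Vert,
\end{equation}
where $\gamma_1,\gamma_2$ are continuous non-decreasing maps from $[0,1]$ onto the domains of the curves. It is the least amplitude of a noise $W$ such that $P\circ\gamma_1=Q\circ\gamma_2+W$. The \emph{discrete} Fr\'echet distance is the analogue for two sequences of points. Our goal is to approximate both within a constant factor, in little more time than it takes to read the input.

These distances are standard tools for comparing trajectories and time series. They can be computed in roughly quadratic time \citep{AG,EM}, and later exact algorithms save only polylogarithmic factors \citep{AAKS,BBMM,CH}. Under the strong exponential time hypothesis, no exact algorithm runs in time $O(n^{2-\eta})$ with $\eta>0$ \citep{Br}. The same is true for approximation factors below $3$, even when $d=1$ \citep{BOS}. Near-linear algorithms with small error are known for restricted inputs, such as $c$-packed curves \citep{DHW}.

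For arbitrary curves, fast algorithms have come with polynomial errors. Up to logarithmic factors, an $O(\alpha)$-approximation takes time $n+n^2/\alpha^2$ in the discrete case \citep{BM,CR} and $n+n^2/\alpha$ in the continuous case \citep{CF,HKOS}. The latter improves to $n+n^2/\alpha^3$ when $d=1$ \citep{HO}. The first constant factor in strongly subquadratic time is due to \citet{CHZ}, who obtain $7+\varepsilon$ in time about $n^{1.99}$. The refinements that we know of lower the factor and the exponent, but leave the exponent far from $1$; we recall, without having rechecked it, a 2026 preprint of L.~Liu and J.~Wang with factor $5+\varepsilon$. For the edit distance, a constant factor in time $n^{1+\varepsilon}$ was reached by \citet{AN}. For the Fr\'echet distance, we are not aware of an algorithm with this running time and even a factor $n^{o(1)}$, in any dimension.

Our construction has a parallel in the work of \citet{RMC} on signals $\phi\circ\gamma+W$ with $\phi$ periodic. They use a descriptor, the persistence diagram, which is invariant under reparametrisation, stable under noise, and additive when the signal is cut into periods. A long signal is then described through one period, and small oscillations are removed by truncation. They do not consider the computation of~\eqref{eq:frechet}, and the diagram is too coarse for it: the signals with vertices $(0,1,0,2,0)$ and $(0,2,0,1,0)$ have the same diagram. We use a different descriptor. A piece of $Q$ is described by the places where it fits into $P$. This descriptor has the same three properties, so all reparametrised copies of a piece can share one description.

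Several other ingredients have precedents. The crossing property of matchings goes back to \citet{AG}, see also \citet{AERW}, and our truncation is the simplification of \citet{AHMW}. The closest earlier work is \citet{CHZ}: they replace a piece of one curve by a randomly sampled piece of the other, for which reachability has been precomputed. Sampling of this kind was used for the edit distance by \citet{CDGKS}, and was made recursive by \citet{BR}, \citet{KS} and \citet{AN}.

The main new ingredient is a bound on the total cost of finding the copies. If a piece recurs often, a copy is found after a few random trials. If it is rare, the search is expensive, but it leaves few possible positions for the matching, and their number can then grow back only linearly. Expensive searches are therefore infrequent. This saves almost a full factor of the number of pieces, at every level of a recursion.

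\subsection*{Contributions and outline}
Section~\ref{sec:relations} defines the descriptor and proves its properties. Section~\ref{sec:computation} shows how to compute it, and Section~\ref{sec:distance} derives the approximation algorithms. Two routine subroutines are deferred to the appendices. Our results are as follows.
\begin{enumerate}
\item We compute, up to a constant factor in the tolerance, all the places where one curve fits into another, in expected time $O(n^{1+\varepsilon})$ (Theorem~\ref{thm:description}).
\item We approximate the Fr\'echet distance within a constant factor $C_\varepsilon$ in the same time (Theorem~\ref{thm:continuous}).
\item We do the same for the discrete distance in any metric space, given only a distance oracle (Theorem~\ref{thm:discrete}).
\end{enumerate}
Section~\ref{sec:periodic} applies the first result to periodic-like signals. All outputs are correct with certainty; only the running time is random.

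\section{Matching relations of curves and their properties}\label{sec:relations}
We work on a real RAM with square roots, and $n\geq3$ bounds the number of edges of every curve. A curve $X$ with $|X|$ edges is a map $[0,|X|]\to\R^d$ which is affine on each \emph{edge} $[e-1,e]$. The edge is identified with its index $e$. We write $X[u,v]$ for the subcurve between positions $u\leq v$, and we regard a point as a curve with one degenerate edge.

We use the triangle inequality for $\dF$ and the following description \citep{AG}. One has $\dF(A,X[u,v])\leq r$ if and only if a continuous path, non-decreasing in both coordinates, joins $(0,u)$ to $(|A|,v)$ within $\{(s,x):\Vert A(s)-X(x)\Vert\leq r\}$. Such a path is an \emph{$r$-matching}.

\subsection{Matching relations}
The \emph{matching relation} of $A$ in $X$ at tolerance $r$ is the set of pairs of edges
\[
M_r(A,X)=\{(e,f):\ e\leq f,\ \dF(A,X[u,v])\leq r\text{ for some }u\leq v\text{ with }u\text{ on }e,\ v\text{ on }f\}.
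\]
We omit $X$ when it is clear. The triangle inequality gives the first property.

\begin{lemma}[Invariance and stability]\label{lem:stability}
If $\dF(A,Z)\leq s$, then $M_r(A,X)\subset M_{r+s}(Z,X)$. In particular, $M_r(A,X)$ does not depend on the parametrisation of $A$.
\end{lemma}

The relation may have quadratically many elements, but it can be stored in linear space. A \emph{sublattice} of $\Z^2$ is a set closed under coordinatewise minimum and maximum.

\begin{lemma}[Crossing]\label{lem:crossing}
$M_r(A,X)$ is a sublattice.
\end{lemma}
\begin{proof}
It suffices to consider $(e,f),(e',f')\in M_r(A)$ with $e<e'$ and $f'<f$. The first matching starts weakly below the second and ends weakly above it, so they meet. Exchanging their final parts shows that $(e,f')$ and $(e',f)$ belong to $M_r(A)$.
\end{proof}

A \emph{band} on an interval of integers $I$ is a set
\[
\{(e,f)\in E_1\times E_2:\ \lambda(e)\leq f\leq\mu(e)\},
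\]
where $E_1,E_2\subset I$ and $\lambda,\mu:I\to\Z\cup\{\pm\infty\}$ are non-decreasing. It is stored as four arrays. The \emph{hull} of a set is the smallest sublattice containing it, and $R\circ R'$ is the set of $(e,f)$ such that $(e,g)\in R$ and $(g,f)\in R'$ for some $g$.

\begin{lemma}[Operations on bands]\label{lem:bands}
The bands on $I$ are exactly the sublattices of $I^2$. The following take time linear in the total length of the intervals involved: finding an element of a band or reporting that it is empty, intersection, composition, the hull of a union, and the inverse image under a non-decreasing map applied to both coordinates. Restriction to a subinterval $I'$ takes time $O(|I'|)$.
\end{lemma}
The proof is in Appendix~\ref{app:bands}. For $\delta\leq r$, a \emph{$(\delta,r)$-description of $A$ on $I$} is a band $R$ on $I$ with
\[
M_\delta(A,X)\cap I^2\ \subset\ R\ \subset\ M_r(A,X).
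\]

\begin{lemma}[A single edge]\label{lem:edge}
If $|A|=1$, a $(\delta,\delta)$-description of $A$ on $I$ can be computed in time $O(|I|\log n)$.
\end{lemma}
The proof is in Appendix~\ref{app:edge}. The next lemma shows that little is lost by recording only the edges $e$ and $f$.

\begin{lemma}[Choice of endpoints]\label{lem:endpoints}
Let $A$ go from $a$ to $b$ and let $(e,f)\in M_r(A,X)$. Take any $u$ on $e$ and $v$ on $f$ with $\Vert X(u)-a\Vert\leq r$ and $\Vert X(v)-b\Vert\leq r$. Then $\max(u,v)$ lies on $f$, and $\dF(A,X[u,\max(u,v)])\leq3r$.
\end{lemma}
\begin{proof}
Take an $r$-matching of $A$ with $X[u_0,v_0]$, where $u_0$ is on $e$ and $v_0$ on $f$. The part of $X$ between $u_0$ and $u$ is a segment in the ball of radius $r$ about $a$. The same holds for $v_0$, $v$ and $b$.

Suppose that $u\leq v$. Replace each position $x$ in the matching by its projection on $[u,v]$. A position which moves stays in one of these two segments, so $X(x)$ moves by at most $2r$. If the new path starts after $u$, complete it by letting $X$ advance along the first segment while $A$ waits at $a$. Do the same at the other end.

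If $u>v$, then $e=f$. A position $x\in[u_0,v_0]$ satisfies either $u_0\leq x\leq u$ or $v<u<x\leq v_0$. In both cases $\Vert X(x)-X(u)\Vert\leq2r$, so $A$ stays within $3r$ of $X(u)$.
\end{proof}

\subsection{Additivity of matching relations}
Suppose that $A=A_1\cdots A_m$ is cut into consecutive pieces and that $(e,f)\in M_\delta(A)$. Recording the edges where a matching passes the cut points gives
\begin{equation}\label{eq:cut}
e=e_0\leq e_1\leq\dots\leq e_m=f\qquad\text{with }(e_{t-1},e_t)\in M_\delta(A_t)\text{ for all }t.
\end{equation}
The converse needs care. Two consecutive pieces may be matched to overlapping parts of an edge, and many such overlaps could add up to a long backward motion.

Call a curve \emph{$r$-straight} if it is within Fr\'echet distance $r$ of its chord, the segment from its first to its last point. This can be tested in linear time (Appendix~\ref{app:edge}). We will use the following fact:
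\begin{equation}\label{eq:straight}
\text{if a curve is within distance $\delta$ of a segment, then all its subcurves are $2\delta$-straight.}
\end{equation}
Indeed, a subcurve is within $\delta$ of a subsegment, and that subsegment is within $\delta$ of the chord of the subcurve.

\begin{proposition}[Additivity]\label{prop:additivity}
Let $A=A_1\cdots A_m$ be cut at vertices. From $(\delta,r)$-descriptions of the pieces on $I$, a $(\delta,45r)$-description of $A$ on $I$ can be computed in time $O(m^2(|A|+|I|)\log n)$.
\end{proposition}
\begin{proof}
We first explain how to glue two matchings. Let $G$ end at the point $p$ where $G'$ starts. Suppose that $G$ is matched with $X[u,v]$, where $\Vert X(v)-p\Vert\leq s$, and that $G'$ has an $s$-matching with $X[u',v']$. Suppose also that $v$ and $u'$ lie on the same edge $g$, and that $v'$ lies on an edge $f\geq g$.

If $v\leq u'$, we wait at $p$ while $X$ goes from $v$ to $u'$, and then follow the second matching. If $v>u'$, we replace each position $x$ of the second matching by $\max(x,v)$, which moves $X(x)$ by at most $2s$. In both cases the first matching is left unchanged and is extended by a part of tolerance $3s$. The new path ends at $\max(v,v')$. This position lies on $f$, and \emph{it equals $v'$ if $f>g$}.

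Now group the pieces greedily. Starting at the first unused piece, take the longest concatenation of consecutive pieces which is $2\delta$-straight, or that piece alone if there is none. Call the groups $G_1,G_2,\dots$. By construction, no concatenation $G_iG_{i+1}$ is $2\delta$-straight.

For a group with one piece, keep the given description. For a larger group, apply Lemma~\ref{lem:edge} to its chord at tolerance $3\delta$. By Lemma~\ref{lem:stability}, the result is a $(\delta,5\delta)$-description of the group. So every group has a $(\delta,5r)$-description.

Form the pairs $G_1G_2,\ G_3G_4,\dots$, possibly leaving the last group alone. For each pair, compose the two bands and intersect with $\{(e,f):e<f\}$. By~\eqref{eq:straight}, $M_\delta(G_iG_{i+1})$ contains no element $(e,e)$. Hence~\eqref{eq:cut} and one gluing show that we obtain a $(\delta,15r)$-description of the pair.

Let $R$ be the composition of the bands of all pairs and, if there is one, of the last group. It contains $M_\delta(A)\cap I^2$ by~\eqref{eq:cut}. Conversely, an element of $R$ comes from a chain of edges in which every link, except perhaps the last, is strictly increasing and every link has a $15r$-matching. Glue these matchings from left to right, with $s=15r$. A strictly increasing link keeps its final position, so the hypothesis of the next gluing holds with the same $s$. Thus $R\subset M_{45r}(A)$.

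The computation uses $O(m^2)$ straightness tests, and $O(m)$ applications of Lemmas~\ref{lem:bands} and~\ref{lem:edge}.
\end{proof}

\subsection{Truncation of small oscillations}
A single edge of $A$ may be matched with many edges of $X$. Removing the small oscillations of $X$ prevents this. Given $\delta$ and a curve $Y$, we say that $(g,g')$ is \emph{slow} for $A$ if there are edges $g=g_0\leq g_1\leq\dots\leq g_{|A|}=g'$ of $Y$ such that
\begin{equation}\label{eq:slow}
g_i-g_{i-1}\leq2\ \text{ for all }i,\qquad (g_i,g_{i'})\in M_{3\delta}(A[i,i'],Y)\ \text{ for all }i<i'.
\end{equation}

\begin{proposition}[Truncation]\label{prop:truncation}
Given $X$ and $\delta>0$, one can compute in time $O(|X|\log n)$ a curve $Y$ and a non-decreasing surjection $\pi$ from the edges of $X$ to those of $Y$, such that the following holds for every curve $A$, going from $a$ to $b$.
\begin{enumerate}
\item If $(e,f)\in M_\delta(A,X)$, then $(\pi(e),\pi(f))$ is slow for $A$.
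\item Let $e\leq f$ be edges of $X$ which come within $\delta$ of $a$ and of $b$ respectively. If $r\geq3\delta$ and $(\pi(e),\pi(f))\in M_r(A,Y)$, then $(e,f)\in M_{4r}(A,X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We choose integers $0=z_0<z_1<\dots<z_q=|X|$ such that each \emph{block} $X[z_{g-1},z_g]$ is $2\delta$-straight while, for $g<q$, the curve $X[z_{g-1},z_g+1]$ is not. Given $z_{g-1}$, doubling followed by bisection finds such a $z_g$ in time $O((z_g-z_{g-1})\log n)$. Let $Y$ have vertices $X(z_0),\dots,X(z_q)$, and let $\pi$ send an edge to the index of its block.

Concatenate the $2\delta$-matchings of the blocks with their chords. For each position $x$ of $X$, choose a position $y(x)$ of $Y$ matched with it, taking $y(z_g)=g$. The map $y$ is non-decreasing, it sends the edge $e$ into the edge $\pi(e)$, and
\begin{equation}\label{eq:simplified}
\dF\big(X[x,x'],Y[y(x),y(x')]\big)\leq2\delta\qquad\text{for }x\leq x'.
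\end{equation}

For the first claim, cut a $\delta$-matching at all vertices of $A$, as in~\eqref{eq:cut}. This gives positions $x_i$ on edges $e_i$, and we set $g_i=\pi(e_i)$. The second condition in~\eqref{eq:slow} follows from~\eqref{eq:simplified}. If $g_i-g_{i-1}\geq3$, then $X[x_{i-1},x_i]$ contains two consecutive blocks, hence a subcurve $X[z_{g-1},z_g+1]$. But $X[x_{i-1},x_i]$ is within $\delta$ of an edge of $A$, which contradicts~\eqref{eq:straight}.

For the second claim, take $u$ on $e$ and $v$ on $f$ with $X(u)$ and $X(v)$ within $\delta$ of $a$ and $b$. Then $Y(y(u))$ and $Y(y(v))$ are within $3\delta\leq r$ of $a$ and $b$. Let $v'=\max(u,v)$, which lies on $f$. Lemma~\ref{lem:endpoints} gives $\dF(A,Y[y(u),y(v')])\leq3r$. By~\eqref{eq:simplified}, $\dF(A,X[u,v'])\leq3r+2\delta\leq4r$.
\end{proof}

\section{Computation of matching relations from recurring pieces}\label{sec:computation}
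This section proves the following result.

\begin{theorem}[Description in almost linear time]\label{thm:description}
For every $\varepsilon>0$ there are a constant $K\geq1$ and a randomised algorithm which, given $\delta>0$ and curves $A,X$ with at most $n$ edges, returns a $(\delta,K\delta)$-description of $A$ on the set of all edges of $X$. Its expected running time is $O(n^{1+\varepsilon})$.
\end{theorem}

\subsection{The recursive structure}
Fix an integer $k\geq\max(2,5/\varepsilon)$ and set
\[
D=\lceil n^{1/k^3}\rceil,\qquad B=D^k,\qquad L=k^2,\qquad w_\ell=B^\ell\quad(0\leq\ell\leq L).
\]
Then $n\leq w_L=O(n)$. Here and below, implicit constants may depend on $k$ and $d$. Define also $K_0=1$ and $K_\ell=540\,(200K_{\ell-1}^2)^k$.

For each level $\ell$, we construct a data structure $\DS_\ell(X,\delta)$. A \emph{query} is a curve $A$ with $|A|\leq w_\ell$, together with an interval $I$ of edges of $X$. The answer is a $(\delta,K_\ell\delta)$-description of $A$ on $I$. Level $0$ is given by Lemma~\ref{lem:edge}.

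Let $\ell\geq1$. Write $\ell'=\max(\ell-k,0)$ and $K=K_{\ell-1}\geq K_{\ell'}$. We use the decreasing thresholds
\[
T_j=3\delta\,(200K^2)^{k-j}\quad(0\leq j\leq k),\qquad\text{and}\qquad\rho_j=4KT_j .
\]

\paragraph{Step 1: preprocessing.}
Compute $Y$ and $\pi$ by Proposition~\ref{prop:truncation}. For $1\leq j\leq k$, build $\DS_{\ell-1}(Y,T_j)$ and $\DS_{\ell'}(Y,\rho_j)$. From now on, matching relations are taken in $Y$ unless stated otherwise.

A \emph{tile} is the set of edges of $Y$ with index in $(2iw_\ell,\,2(i+2)w_\ell]$, for some integer $i\geq0$. Its \emph{first half} consists of the indices at most $2(i+1)w_\ell$. Mark the vertices of $Y$ whose index is a multiple of $w_{\ell'}$, and call the subcurve between two consecutive marked vertices a \emph{standard piece}. For each tile $H$, each standard piece in $H$ and each $j$, query $\DS_{\ell'}(Y,\rho_j)$ with this piece and the interval $H$, and store the answer.

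\paragraph{Step 2: reduction of a query to tiles.}
Let $(A,I)$ be a query. Cut $A$ into $m\leq B$ \emph{windows} $A_1,\dots,A_m$ of at most $w_{\ell-1}$ edges. For each tile $H$ whose first half meets $\pi(I)$, Steps 3--5 produce a band $R_H$ on $H$ such that
\begin{equation}\label{eq:tile}
\{\text{pairs in $H^2$ which are slow for $A$}\}\ \subset\ R_H\ \subset\ M_{45T_0}(A).
\end{equation}
Take the hull of the union of these bands, and then its inverse image under $\pi$ in $I^2$. Keep the pairs $(e,f)$ with $e\leq f$ whose edges come within $\delta$ of the first and the last point of $A$ respectively. This band is the answer.

\paragraph{Step 3: search for a copy of a window.}
Divide $H$ into at most $2B$ consecutive \emph{slots} $h_1,h_2,\dots$ of $2w_{\ell-1}$ edges, the last one possibly shorter. Put $h_i^+=h_i\cup h_{i+1}$, a missing slot being empty. We treat the windows in order, and keep a set $U_t$ of \emph{candidate} slots for $A_t$. The set $U_1$ contains all slots.

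The search for $A_t$ has stages $j=1,\dots,k$. To \emph{probe} the slot $i$ at stage $j$ is to query $\DS_{\ell-1}(Y,T_j)$ with $(A_t,h_i^+)$. The probe \emph{succeeds} if the answer is not empty. At a stage $j<k$, we probe $\lceil\kappa D^j\ln n\rceil$ independent uniform elements of $U_t$, where $\kappa$ is a constant chosen below. At stage $k$, we probe all of $U_t$. The search stops at the first success. If there is none, we abort and set $R_H=\emptyset$.

A success in slot $i$ at stage $j$ gives a pair in $M_{KT_j}(A_t)$. By Lemma~\ref{lem:endpoints}, we obtain a subcurve $Z$ of $Y$, lying in $h_i^+$, with
\begin{equation}\label{eq:copy}
\dF(A_t,Z)\leq3KT_j .
\end{equation}

\paragraph{Step 4: description of the window through its copy.}
Cut $Z$ at its interior marked vertices. This gives $O(B^{k-1})$ pieces, because $|Z|\leq4w_{\ell-1}$. All but the first and the last are standard pieces in $H$, whose descriptions at tolerance $\rho_j$ are stored. The first and the last have at most $w_{\ell'}$ edges, and we describe them on $H$ by querying $\DS_{\ell'}(Y,\rho_j)$. Proposition~\ref{prop:additivity} then yields a $(\rho_j,45K\rho_j)$-description $G_t$ of $Z$ on $H$.

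We have $3\delta+3KT_j\leq\rho_j$ and $45K\rho_j+3KT_j\leq T_{j-1}$. Hence~\eqref{eq:copy} and Lemma~\ref{lem:stability} give
\begin{equation}\label{eq:window}
M_{3\delta}(A_t)\cap H^2\ \subset\ G_t\ \subset\ M_{T_{j-1}}(A_t).
\end{equation}
So one copy of $A_t$ suffices to describe it on the whole tile.

\paragraph{Step 5: update of the candidates.}
Let
\[
V_t=\{i\in U_t:\ G_t\text{ meets }h_i^+\times h_i^+\}.
\]
If $V_t$ is empty, we abort and set $R_H=\emptyset$. Otherwise, $U_{t+1}$ consists of the slots in $V_t\cup(V_t+1)$. If all windows have been treated without aborting, we apply Proposition~\ref{prop:additivity} to $G_1,\dots,G_m$ and call the result $R_H$. This is legitimate since, by~\eqref{eq:window}, they are $(3\delta,T_0)$-descriptions of the windows.

\subsection{Correctness and running time}

\begin{proposition}[Correctness]\label{prop:correct}
Whatever the random choices, $\DS_\ell(X,\delta)$ answers each query $(A,I)$ with a $(\delta,K_\ell\delta)$-description of $A$ on $I$.
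\end{proposition}
\begin{proof}
We argue by induction on $\ell$, and first prove~\eqref{eq:tile}. If we do not abort, $R_H$ is a $(3\delta,45T_0)$-description of $A$ on $H$, and slow pairs belong to $M_{3\delta}(A)$. It remains to show that we do not abort when $H^2$ contains a slow pair.

Let $e_0\leq\dots\leq e_m$ be the edges which~\eqref{eq:slow} attaches to the ends of the windows. They lie in $H$, and they satisfy $e_t-e_{t-1}\leq2w_{\ell-1}$ and $(e_{t-1},e_t)\in M_{3\delta}(A_t)$. Suppose that $e_{t-1}\in h_i$ with $i\in U_t$, which is true for $t=1$. Then $e_t\in h_i^+$. As $T_k=3\delta$, the probe of slot $i$ at stage $k$ would succeed, so the search finds a copy. By~\eqref{eq:window}, $(e_{t-1},e_t)\in G_t$, so $i\in V_t$. The slot of $e_t$ is $i$ or $i+1$, and therefore belongs to $U_{t+1}$. This proves~\eqref{eq:tile}.

Now let $(e,f)\in M_\delta(A,X)\cap I^2$. By Proposition~\ref{prop:truncation}, $(\pi(e),\pi(f))$ is slow, so $\pi(f)-\pi(e)\leq2w_\ell$. Both edges then lie in the tile whose first half contains $\pi(e)$, and $(e,f)$ belongs to the answer. Conversely, the hull in Step 2 is contained in $M_{45T_0}(A,Y)$ by Lemma~\ref{lem:crossing}. By Proposition~\ref{prop:truncation}, the answer is contained in $M_{180T_0}(A,X)$, and $180T_0=K_\ell\delta$.
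\end{proof}

We turn to the number of probes. Say that the slot $i$ is \emph{$T$-near} to $A_t$ if $M_T(A_t)$ meets $h_i^+\times h_i^+$. By Proposition~\ref{prop:correct}, a probe of a $T_j$-near slot at stage $j$ always succeeds. A stage $j<k$ is \emph{unlucky} if it has no success although more than $D^{-j}|U_t|$ candidates are $T_j$-near. Conditionally on the past, a stage is unlucky with probability at most
\begin{equation}\label{eq:unlucky}
(1-D^{-j})^{\kappa D^j\ln n}\leq n^{-\kappa}.
\end{equation}

\begin{lemma}[Few probes]\label{lem:probes}
If no stage is unlucky, Steps 3--5 make $O(BD\log^2n)$ probes in one tile.
\end{lemma}
\begin{proof}
The first $j$ stages of a search make $O(D^j\log n)$ probes. This includes $j=k$, since $|U_t|\leq2B=2D^k$. In particular, a window at which we abort costs $O(B\log n)$ probes, and there is at most one such window.

Consider any other window $A_t$, and let $j$ be the stage of its success. We claim that
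\[
|V_t|\leq D^{-(j-1)}|U_t| .
\]
This is trivial for $j=1$. For $j\geq2$, every slot in $V_t$ is $T_{j-1}$-near by~\eqref{eq:window}. Stage $j-1$ had no success and was not unlucky, so the claim follows. The number of probes for $A_t$ is therefore
\begin{equation}\label{eq:ratio}
O\Big(D\log n\ \frac{|U_t|}{|V_t|}\Big).
\end{equation}

It remains to sum these ratios. For $s<t$, Step 5 gives $U_t\subset V_s+\{0,1,\dots,t-s\}$, and so
\[
|U_t|\leq2(t-s)\,|V_s| .
\]
Fix an integer $a\geq0$, and let $t_1<t_2<\dots$ be the indices with $2^a\leq|V_t|<2^{a+1}$. The ratio at $t_1$ is at most $2B$. For $p\geq2$, the last inequality with $s=t_{p-1}$ bounds the ratio at $t_p$ by $4(t_p-t_{p-1})$. These ratios thus add up to at most $6B$. Since $1\leq|V_t|\leq2B$, at most $\log_2(4B)$ values of $a$ occur. Hence
\[
\sum_t\frac{|U_t|}{|V_t|}\leq6B\log_2(4B),
\]
and we conclude by~\eqref{eq:ratio}.
\end{proof}

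\begin{proposition}[Running time]\label{prop:time}
Let $c_\ell=B^{2k}D^\ell(\ln n)^{2\ell+1}$. If no stage at any level is unlucky, a query to $\DS_\ell(X,\delta)$ takes time $O((|I|+w_\ell)\,c_\ell)$, and building the structure takes time $O(nB^kc_\ell)$.
\end{proposition}
\begin{proof}
The claim holds for $\ell=0$. For $\ell\geq1$, a query treats $O(1+|I|/w_\ell)$ tiles, and the rest of Step 2 takes time $O(|I|+w_\ell)$. We show that one tile costs $O(w_\ell c_\ell)$.
\begin{itemize}
\item A probe costs $O(w_{\ell-1}c_{\ell-1})$. By Lemma~\ref{lem:probes}, all probes cost $O(w_\ell\,c_{\ell-1}D\log^2n)=O(w_\ell c_\ell)$.
\item Step 4 makes at most $2B$ queries at level $\ell'$, on an interval of length at most $4w_\ell$. If $\ell\geq k$, they cost $O(Bw_\ell c_{\ell-k})$, and $Bc_{\ell-k}=D^kc_{\ell-k}\leq c_\ell$. If $\ell<k$, they cost $O(Bw_\ell\log n)$ by Lemma~\ref{lem:edge}.
\item Proposition~\ref{prop:additivity} is applied at most $B$ times with $O(B^{k-1})$ pieces, and once with at most $B$ pieces. This costs $O(B^{2k}w_\ell\log n)$.
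\item Each set $V_t$ is found in time $O(w_\ell)$, by Lemma~\ref{lem:bands}.
\end{itemize}
In Step 1, there are $O(1+n/w_\ell)$ tiles, each containing $O(B^k)$ standard pieces. Each piece costs $O(w_\ell c_{\ell'})$, for a total of $O(nB^kc_{\ell'})$. In addition, we compute $Y$ and build $2k$ structures of lower level on it, and $|Y|\leq n$. The induction has depth at most $L$, so the constants depend only on $k$ and $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:description}]
Build $\DS_L(X,\delta)$ and query it with $A$ and all edges of $X$. The answer is correct, with constant $K_L$, by Proposition~\ref{prop:correct}. We have $B^kc_L=D^{4k^2}(\ln n)^{2L+1}$ and $D^{4k^2}=O(n^{4/k})$. If no stage is unlucky, the total time is thus $O(n^{1+5/k})=O(n^{1+\varepsilon})$.

In any execution, a query or a construction makes polynomially many recursive calls and spends polynomial time otherwise. The depth of the recursion is bounded in terms of $k$. So the time and the number of stages are always $O(n^\gamma)$, with an exponent $\gamma$ which depends on $k$ but not on $\kappa$. Take $\kappa=2\gamma$. By~\eqref{eq:unlucky}, executions with an unlucky stage have probability $O(n^{-\gamma})$, and they contribute $O(1)$ to the expected time.
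\end{proof}

\subsection{Discussion}
Two features of the construction keep the errors bounded. First, every copy $Z$ is certified by a direct comparison with its window, at a level below the current one. The candidates only decide where to look, so an error made for one window is not passed on to the next. Second, the thresholds decrease as the samples grow. This ensures that a slot which survives a success at stage $j$ would have been a success at stage $j-1$.

The price is a large constant. The recursion for $K_\ell$ gives $K_L\leq\exp\exp(O(k^2\log k))$, so the algorithm is of theoretical interest only. In particular, we improve the running time of \citet{CHZ} but not their approximation factor. We do not know whether a factor independent of $\varepsilon$ is possible in time $O(n^{1+\varepsilon})$, or whether the randomness can be removed.

\section{Approximation of the Fr\'echet distance}\label{sec:distance}

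\subsection{Polygonal curves}
\begin{theorem}\label{thm:continuous}
For every $\varepsilon>0$, there are a constant $C_\varepsilon$ and a randomised algorithm which, given polygonal curves $P,Q$ in $\R^d$ with at most $n$ edges, returns a number in $[\dF(P,Q),\,C_\varepsilon\dF(P,Q)]$ in expected time $O(n^{1+\varepsilon})$.
\end{theorem}
\begin{proof}
Write $\Delta=\dF(P,Q)$. Given $\delta>0$, apply Theorem~\ref{thm:description} with $\varepsilon/2$, $A=Q$ and $X=P$. We \emph{accept} $\delta$ if the band contains $(1,|P|)$ and if the first points of the curves, as well as their last points, are within $\delta$ of each other. Every $\delta\geq\Delta$ is accepted. If $\delta$ is accepted, then $\Delta\leq3K\delta$ by Lemma~\ref{lem:endpoints}.

\citet{CF} give a deterministic $O(n)$-approximation of $\Delta$ in time $O(n\log n)$. If it is zero, we return zero. Otherwise, it provides $O(\log n)$ powers of two, one of which lies in $[\Delta,2\Delta]$. We test them all, and return $3K$ times the smallest accepted one. This number lies in $[\Delta,6K\Delta]$.
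\end{proof}

\subsection{Sequences in a metric space}
Let $P$ and $Q$ now be sequences of points in a metric space, whose distance can be evaluated in constant time. A \emph{coupling} is a path of pairs of indices, from the first pair to the last, in which each step increases one or both indices by one. The discrete Fr\'echet distance is the minimum, over couplings, of the largest distance between coupled points \citep{EM}. It satisfies the triangle inequality.

\begin{theorem}\label{thm:discrete}
Theorem~\ref{thm:continuous} holds for the discrete Fr\'echet distance between sequences of at most $n$ points in any metric space.
\end{theorem}
\begin{proof}
Let $M_r(A,X)$ be the set of pairs of \emph{vertices} $e\leq f$ such that $A$ is within discrete distance $r$ of $(x_e,\dots,x_f)$. Let $|A|$ be the number of steps of $A$, and let consecutive pieces share their common vertex. Tiles and slots now consist of vertices. Section~\ref{sec:computation} uses only the statements of Section~\ref{sec:relations}, so it is enough to check their analogues.

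Lemmas~\ref{lem:stability} and~\ref{lem:bands} are unchanged. Lemma~\ref{lem:crossing} holds because two couplings, drawn as polygonal lines, can only meet if they share a pair of indices. Lemma~\ref{lem:endpoints} is not needed, since a pair $(e,f)$ determines the subsequence. Additivity is exact: $M_r(A_1A_2)=M_r(A_1)\circ M_r(A_2)$. For Lemma~\ref{lem:edge}, let $N_a$ be the band of pairs $e\leq f$ such that $x_e,\dots,x_f$ are all within $\delta$ of $a$. For $A=(a,b)$, we have
\[
M_\delta(A)=N_a\circ\{(g,g'):g\leq g'\leq g+1\}\circ N_b .
\]

For Proposition~\ref{prop:truncation}, scan $X$ and start a new block at the first vertex which is farther than $2\delta$ from the start of the current block. Let $Y$ be the sequence of starts, and let $\pi$ give the index of the block. For $e\leq f$, the subsequence of $X$ from $e$ to $f$ is within $2\delta$ of the subsequence of $Y$ from $\pi(e)$ to $\pi(f)$. This gives the second claim and the second condition in~\eqref{eq:slow}. In a coupling of tolerance $\delta$, no vertex of $A$ is coupled with two consecutive starts. One step of $A$ therefore passes at most two starts, which is the first condition in~\eqref{eq:slow}.

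We obtain a test which accepts every $\delta\geq\Delta$, and accepts $\delta$ only if $\Delta\leq K\delta$. It remains to locate $\Delta$ within a polynomial factor. Let $s_1<\dots<s_p$ be the distinct positive lengths of the steps of $P$ and $Q$, and put $s_0=0$ and $s_{p+1}=\infty$. Bisection with $O(\log n)$ tests finds an index $a$ with $s_a\leq\Delta\leq Ks_{a+1}$. If $\Delta\geq s_{a+1}/3$, we have located $\Delta$.

Otherwise, call a step \emph{long} if its length is at least $s_{a+1}$. In an optimal coupling, when one sequence makes a long step, the other moves by at least $s_{a+1}-2\Delta>s_a$, so it makes a long step too. Cutting at the long steps thus divides $P$ and $Q$ into the same number of parts, and the first points of corresponding parts are coupled. Let $\sigma$ be the largest distance between these points. Each part has diameter at most $ns_a$, so
\[
\max(\sigma,s_a)\leq\Delta\leq\sigma+2ns_a .
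\]
If the numbers of parts agree and $\sigma=s_a=0$, we return zero. If not, we test the $O(\log n)$ powers of two arising from the two cases, and return $K$ times the smallest accepted one.
\end{proof}

\section{Application to periodic-like signals}\label{sec:periodic}
Let $\phi:\R\to\R^d$ be periodic and polygonal, and let $S$ be a polygonal signal. We ask whether $S$ follows the model of \citet{RMC} with template $\phi$ and noise of amplitude $\delta$, in the sense that $\dF(S,\phi[u,v])\leq\delta$ for some $u\leq v$. Both the phase and the number of periods are unknown.

\begin{theorem}\label{thm:periodic}
Suppose that $S$ and one period of $\phi$ have at most $n$ edges each. For every $\varepsilon>0$, there are a constant $C$ and a test running in expected time $O(n^{1+\varepsilon})$ which accepts if $\dF(S,\phi[u,v])\leq\delta$ for some $u\leq v$, and rejects if $\dF(S,\phi[u,v])>C\delta$ for all $u\leq v$.
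\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:truncation} to one period, and let $q$ be the number of blocks. If $q=1$, the chord is a point, and $\phi$ stays within $2\delta$ of $\phi(0)$. It then suffices to test whether $S$ stays within $3\delta$ of $\phi(0)$.

If $q\geq2$, extend the blocks and the curve $Y$ periodically. Of two consecutive blocks, at least one is not the last of its period. By~\eqref{eq:straight}, a subcurve of $\phi$ within $\delta$ of a segment cannot contain three consecutive blocks. Along a $\delta$-matching of $S$ with $\phi[u,v]$, the index of the block therefore increases by at most three per edge of $S$. By periodicity, we may assume that the matching starts in the first period. Then $M_{3\delta}(S,Y')\neq\emptyset$, where $Y'$ consists of the first $q+3|S|$ edges of the extension of $Y$.

Apply Theorem~\ref{thm:description} to $S$ and $Y'$ at tolerance $3\delta$, and accept if the band is not empty. In that case, $S$ is within $3K\delta$ of a subcurve of $Y'$, hence within $(3K+2)\delta$ of a subcurve of $\phi$.
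\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:bands}}\label{app:bands}
Let $(e,f)$ and $(e',f')$ belong to a band, with $e\leq e'$ and $f'\leq f$. Then
\[
\lambda(e)\leq\lambda(e')\leq f'\leq f\leq\mu(e)\leq\mu(e'),
\]
so $(e,f')$ and $(e',f)$ belong to it too. A band is thus a sublattice.

Given $R\subset I^2$, let $E_1,E_2$ be its projections, and put
\[
\lambda(e)=\min\{f':(e',f')\in R,\ e'\geq e\},\qquad\mu(e)=\max\{f':(e',f')\in R,\ e'\leq e\}.
\]
This defines a band containing $R$. For a point $(e,f)$ of this band, $R$ contains a point $p_1$ with first coordinate $e$, and a point $p_2$ in $[e,\infty)\times(-\infty,f]$. It also contains a point $p_3$ in $(-\infty,e]\times[f,\infty)$, and a point $p_4$ with second coordinate $f$. Then $(e,f)=(p_1\wedge p_2)\vee(p_3\wedge p_4)$. So this band is the hull of $R$, and every sublattice is a band. Moreover, the hull can be computed in linear time from $E_2$ and the extreme elements of the rows $R(e)=\{f:(e,f)\in R\}$.

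For a band, tables of successors and predecessors in $E_2$ give the extreme elements of all rows in linear time, and so decide emptiness. The transposed relation is a band with bounds $f\mapsto\min\{e:\mu(e)\geq f\}$ and $f\mapsto\max\{e:\lambda(e)\leq f\}$, which are found by one scan. We can therefore compute both projections, and hence the hull of a union. Intersections, restrictions and inverse images are read off the four arrays.

The composition of two sublattices $R,R'$ is a sublattice, so it equals its hull. The extreme elements of the non-empty rows $R'(g)$ are non-decreasing in $g$. Let $g_-$ and $g_+$ be the least and the greatest element of $R(e)$ for which $R'(g)\neq\emptyset$; they are again given by successor and predecessor tables. The row of $e$ in $R\circ R'$ has minimum $\min R'(g_-)$ and maximum $\max R'(g_+)$, and it is empty if there is no such element. The same computation for the transposed relations gives the second projection. \qed

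\section{Proof of Lemma~\ref{lem:edge}}\label{app:edge}
Let $A$ be the segment from $a$ to $b$. For a vertex $g$ of $X$, let
\[
J_g=\{s\in[0,1]:\Vert A(s)-X(g)\Vert\leq\delta\},
\]
which is an interval. Call $g\leq g'$ a \emph{conflict} if $\min J_g>\max J_{g'}$, with $\min\emptyset=+\infty$ and $\max\emptyset=-\infty$.

Let $e<f$. By convexity, a matching can be interpolated linearly between the vertices of $X$. Hence $(e,f)\in M_\delta(A)$ if and only if the edge $e$ comes within $\delta$ of $a$, the edge $f$ comes within $\delta$ of $b$, and there is a non-decreasing choice of points $s_g\in J_g$ for $e\leq g<f$. Such a choice exists exactly when $[e,f-1]$ contains no conflict. For one subcurve, this can be checked with a running maximum, which gives the linear-time test of straightness.

For each $g'\in I$, a search in a balanced tree of maxima finds the largest $g\in I$ in conflict with it, in time $O(\log n)$. One scan then gives $\mu(e)$, the least $g'$ such that $[e,g']$ contains a conflict. The pairs $e<f$ of $M_\delta(A)\cap I^2$ thus form a band with bounds $\lambda(e)=e+1$ and $\mu(e)$. Each pair $(e,e)$ is tested in constant time, by comparing the parts of the edge which are within $\delta$ of $a$ and of $b$. The union of these two bands is $M_\delta(A)\cap I^2$. It equals its hull by Lemma~\ref{lem:crossing}, and Lemma~\ref{lem:bands} computes it. \qed

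\end{document}
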